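# Edge universality for non-Hermitian random matrices: the threshold is 8/3 moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real matrix with i.i.d. centered entries $\xi$ of unit variance has Ginibre statistics at the spectral edge if and only if $t^{8/3}\mathbb P(|\xi|>t)\to0$. The same holds for complex entries with i.i.d. real and imaginary parts. We also prove the Gumbel laws for the spectral radius and the rightmost eigenvalue, for real and complex matrices, under $8/3+\varepsilon$ moments. Earlier results assumed all moments, and the real Gumbel laws were open even for random signs. The main tool is a total variation comparison theorem for eigenvalue counts, which uses no Hermitization and no local law.

## 1. Introduction

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). Throughout, $\xi$ is an $\mathbb F$-valued random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and with $\mathbb E\xi^2=0$ in the complex case. Let $X=n^{-1/2}(\xi_{ij})$ be the $n\times n$ matrix built from independent copies of $\xi$. Write $\lambda_i(X)$ for its eigenvalues and $\rho(X)$ for its spectral radius. Let $Y$ be the Gaussian (Ginibre) matrix over $\mathbb F$.

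We say that **edge universality** holds if, for every $|z_0|=1$ and every continuous, compactly supported $f\ge0$,
$$\mathbb E\,e^{-\sum_i f(\sqrt n(\lambda_i(X)/z_0-1))}-\mathbb E\,e^{-\sum_i f(\sqrt n(\lambda_i(Y)/z_0-1))}\to0 .$$
We say that the **Gumbel laws** hold if, for every real $x$,
$$\mathbb P\Big(\rho(X)\le 1+\sqrt{\tfrac{\gamma}{4n}}+\tfrac{x}{\sqrt{4n\gamma}}\Big)\to e^{-\frac\beta2e^{-x}},\qquad \gamma=\log\frac{n}{2\pi\log^2n},$$
and the same holds for $\max_i\operatorname{Re}\lambda_i(X)$ with $\gamma$ replaced by $\gamma'=\frac12\log\frac{n}{2\pi^4\log^5n}$.

Bao, Cheong, Lee and Li [BCLL] detect signals in heavy-tailed noise by looking for eigenvalues beyond the edge of a non-Hermitian spectrum. Their rule uses a margin of order $n^{-1/2}$, motivated by the Gumbel law for complex light-tailed matrices. They apply it to real Student noise with 2.2 degrees of freedom. This raises a basic question: for which entry laws is the edge that of a Gaussian matrix? For Wigner matrices the answer is the Lee–Yin condition $t^4\mathbb P(|\xi|>t)\to0$ [LY].

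### Previous results

- Finite variance implies $\rho(X)\to1$ in probability. This is due to Bordenave, Chafaï and García-Zelada [BCG], following [BCCT].
- Tao and Vu [TV] proved local universality when four moments match the Gaussian ones. Cipolloni, Erdős and Schröder [CES] proved edge universality, at the level of correlation functions, when all moments are finite.
- Cipolloni, Erdős and Xu [CEX] proved the Gumbel law for complex entries with all moments. They left the real case to future work.
- He [He] proved edge universality for Erdős–Rényi digraphs of average degree at least $n^\varepsilon$.

### New results

**Theorem 1.** If
$$\lim_{t\to\infty}t^{8/3}\,\mathbb P(|\xi|>t)=0,\tag{1}$$
then edge universality holds. If $\xi$ is real, or has i.i.d. real and imaginary parts, then (1) is also necessary.

**Theorem 2.** If $\mathbb E|\xi|^p<\infty$ for some $p>8/3$, then the Gumbel laws hold, for both $\mathbb F=\mathbb R$ and $\mathbb F=\mathbb C$.

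The next result shows that the exponent in Theorem 2 is sharp.

**Theorem 3.**

(a) If $\mathbb E|\xi|^p<\infty$ with $2<p\le8/3$, then $\mathbb P(\rho(X)\le1+n^{4/p-2+\varepsilon})\to1$ for every $\varepsilon>0$.

(b) If $\xi$ is real and $\mathbb P(|\xi|>t)\asymp t^{-\nu}$ with $2<\nu<8/3$, then $\liminf_n\mathbb P(\rho(X)>1+n^{4/\nu-2})>0$.

Heuristically, the empirical variance of the $n^2$ entries fluctuates by $n^{4/\nu-2}$. This equals the eigenvalue spacing $n^{-1/2}$ at $\nu=8/3$.

**Theorem 4.** Let $\xi$ be symmetric with finite fourth moment. Keep each $\xi_{ij}$ independently with probability $d/n$, and normalize the matrix by $d^{-1/2}$. Then edge universality holds whenever $d\to\infty$, however slowly. The Gumbel laws hold if $d\ge n^\varepsilon$.

The last result concerns the model of [BCLL]:
$$\mathcal Y=\begin{pmatrix}0&S+\Sigma X_1\\(S+\Sigma X_2)^*&0\end{pmatrix},\qquad \mathcal S=\begin{pmatrix}0&S\\S^*&0\end{pmatrix}.$$
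Here $X_1,X_2$ are independent real $n'\times n$ matrices with $n'/n\to c\in(0,\infty)$. Their entries are $\sqrt{t_{ij}/n}$ times independent copies of $\xi$, where $t_{ij}\asymp1$. The matrices $S$ and $\Sigma-I$ have fixed rank, $\|S\|+\|\Sigma^{-1}\|\le C$, and $\|\Sigma\|\le n^{1/4-\varepsilon}$. Put $\rho_*=(\|(t_{ij})\|/n)^{1/2}$.

**Theorem 5.** Assume only finite variance. Let $K$ be a circle in a fixed bounded region, at distance at least a fixed $\delta>0$ from $\{|z|\le\rho_*\}\cup\operatorname{spec}\mathcal S$. With probability tending to one, $\mathcal Y$ and $\mathcal S$ have the same number of eigenvalues inside $K$.

In [BCLL] this requires either all moments, or $\Sigma=I$ and $t_{ij}=1$.

We do not decide the Gumbel laws on the borderline $p=8/3$, and we do not identify the limit law below it. Theorem 4 does not cover unsigned adjacency matrices.

### Facts quoted about the Ginibre matrix

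**(G1)** The non-real eigenvalues of $Y$ have intensity at most $\frac n\pi e^{-n|z|^2}\sum_{k<n}(n|z|^2)^k/k!$. This is at most $n/\pi$, and at most $\frac n\pi e^{-n(|z|^2-1-\log|z|^2)}$ for $|z|\ge1$. The real eigenvalues have intensity at most $C\sqrt n$ on $\mathbb R$. See [Ed, EKS, TV].

**(G2)** For non-real $z_0$ on the unit circle and even $n\to\infty$, the points $\sqrt n(\lambda_i(Y)/z_0-1)$ converge in law to a determinantal process. The limit does not depend on $z_0$. It has a Hermitian kernel and positive intensity, and it is invariant under imaginary translations [BS, TV].

**(G3)** The Gumbel laws hold for $Y$ [Ri, RS, Be, AP, CESX].

## 2. The comparison theorem

Let $L(z)$ be an entire $n\times n$ matrix function. Usually $L(z)=z$. Write $G_M(z)=(L(z)-M)^{-1}$.

Let $K\subset\mathbb C$ be compact, and let $K_t$ be its closed $t$-neighborhood. Suppose $K$ is covered by $\mathcal N$ closed discs of radius $r$ with centers $z_k\in K$. Define
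$$\Omega=\{M\in\mathbb F^{n\times n}:L(z)-M\text{ is invertible on }K\},\qquad \mathcal R_p(M)=\sum_{a,b}\sup_{z\in K_{2r}}|G_M(z)_{ab}|^p .$$
We set $\mathcal R_p=\infty$ if invertibility fails somewhere on $K_{2r}$.

**Theorem 6.** Let $2<p\le4$. Let $X=(x_{ij})$ and $Y=(y_{ij})$ be any two random matrices with independent entries in $\mathbb F$. Suppose that $x_{ij}$ and $y_{ij}$ have the same mixed moments of every order less than $p$, and that $\mathbb E|x_{ij}|^p,\mathbb E|y_{ij}|^p\le\mu$. Then for every $B>0$ and every union $\mathcal U$ of connected components of $\Omega$,
$$\mathbb P(X\in\mathcal U)\ge\mathbb P(Y\in\mathcal U,\ \mathcal R_p(Y)\le B)-\mathrm{Err},$$
where
$$\mathrm{Err}=C\log^8(2\mathcal N)\,\mu B+\sum_{i,j}\mathbb P(B|y_{ij}|^p>c)$$
and $C,c>0$ are absolute constants.

When $L(z)=z$, the numbers of eigenvalues in the components of $\mathbb C\setminus K$ are locally constant on $\Omega$. Hence the joint laws of these counts for $X$ and $Y$ satisfy
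$$d_{\rm TV}\le\mathbb P(\mathcal R_p(Y)>B)+\mathrm{Err}.\tag{2}$$
The sum in Err tends to zero if $Y$ is Ginibre and $B\le n^{p/2-\varepsilon}$. This holds in all our Gaussian applications.

The proof is a Lindeberg replacement, as in [TV], with the Bernoulli interpolation used in [KY]. The new point is that the entrywise $\ell^p$ norm of the resolvent controls its own sensitivity to the entries. No a priori estimate on $X$ is therefore needed.

**Proof.**

*Step 1: norms.* If $f(z_k+r\zeta)=\sum_la_l\zeta^l$, put
$$\|f\|_{(k)}=3\Big(\sum_l(1+l)^2|a_l|^2\Big)^{1/2}.$$
This is a Hilbert norm, and $\sum|a_l|\le\frac12\|f\|_{(k)}$. Young's inequality and $1+l+l'\le(1+l)+(1+l')$ show that it is submultiplicative.

Choose an even integer $q\in[4+\log\mathcal N,\,6+\log\mathcal N]$ and set $\|f\|=(\sum_k\|f\|_{(k)}^q)^{1/q}$. This norm is submultiplicative and dominates the supremum over the discs. By Cauchy's estimates, $\|f\|\le C_0\sup_{K_{2r}}|f|$ with $C_0$ absolute.

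For a matrix or vector $A$ of functions, let $\|A\|_*$ be the $\ell^p$ norm of the norms of its entries. Then
$$\|f\,vw^T\|_*\le\|f\|\,\|v\|_*\|w\|_* .\tag{3}$$

Let $b=C_0B^{1/p}$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Define
$$F(M)=1_{\mathcal U}(M)\,\chi\big(\|G_M/b\|_*^p\big),$$
where $\|G_M\|_*=\infty$ if invertibility fails on one of the discs. Then $F\le1_{\mathcal U}$, with equality when $\mathcal R_p\le B$. It suffices to prove $\mathbb EF(X)\ge\mathbb EF(Y)-\mathrm{Err}$.

*Step 2: smoothness of the norm.* Let $\ell=\lceil p\rceil-1$. By Hölder's inequality, $\|f\|^q$ is the diagonal of a real $q$-linear form of norm at most one. The chain rule on the unit sphere and homogeneity show that $\psi(f)=\|f\|^p$ satisfies
$$\|D^k\psi(f)\|\le Cq^k\|f\|^{p-k}\qquad(k\le4,\ f\ne0).$$
Hence the Taylor polynomial of degree $\ell$ at $f$ approximates $\psi(f+h)$ within $Cq^4\|h\|^p$. For $\|h\|\le\|f\|/2$ this is Taylor's theorem. Otherwise, bound each term separately, using the zero polynomial at $f=0$.

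Sum over the entries and use Hölder's inequality again. For $\|A\|_*\le4$ we obtain real $k$-linear forms $T_k$ such that
$$\|A+H\|_*^p=\sum_{k\le\ell}T_k(H,\dots,H)+O(q^4\|H\|_*^p),\qquad\|T_k\|\le Cq^k.\tag{4}$$

*Step 3: changing one entry.* Write $G=G_M$ and $E_{ij}=e_ie_j^T$. The Sherman–Morrison formula reads
$$G_{M+xE_{ij}}=G+\frac{x}{1-xG_{ji}}\,Ge_i\,e_j^TG .\tag{5}$$
Together with (3), it gives
$$\|G\|_*\le2b\ \text{ and }\ |x|\le\tfrac1{4b}\quad\Longrightarrow\quad\|G_{M+xE_{ij}}\|_*\le4b.\tag{6}$$

When $\|G\|_*\le4b$, put
$$w_{ij}(M)=\|G_{ji}\|+b^{-1}\|Ge_i\|_*\|e_j^TG\|_*,$$
and otherwise put $w_{ij}(M)=0$. The key inequality is
$$\sum_{i,j}w_{ij}(M)^p\le2^p\big((4b)^p+b^{-p}(4b)^{2p}\big)\le CB.\tag{7}$$

We claim that if $\|G\|_*\le4b$, there is a polynomial $P$ of degree at most $\ell$ in $\operatorname{Re}x,\operatorname{Im}x$ such that
$$|F(M+xE_{ij})-P(x)|\le Cq^8\,w_{ij}(M)^p\,|x|^p\qquad\text{for all }x\in\mathbb F.\tag{8}$$

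Let $\zeta=q^2w_{ij}x$, and first suppose $|\zeta|\le1$. Then $1-xG_{ji}$ does not vanish on the discs, so $M+xE_{ij}$ stays in one component of $\Omega$. By (3) and (5),
$$(G_{M+xE_{ij}}-G)/b=\sum_{k\ge1}x^kH_k,\qquad\|H_k\|_*\le w_{ij}^k .$$
Substitute this into (4). It follows that $\|G_{M+xE_{ij}}/b\|_*^p$ equals a polynomial in $\operatorname{Re}\zeta,\operatorname{Im}\zeta$, of degree at most $\ell$ and with bounded coefficients, plus $O(|\zeta|^p)$. Composition with $\chi$ preserves this property.

For $|\zeta|>1$, both $F$ and the polynomial are $O(|\zeta|^p)$. This proves (8).

*Step 4: interpolation.* Let $M^t$ have independent entries, equal to $x_{ij}$ with probability $t$ and to $y_{ij}$ otherwise. Let $f_{ij}(a)$ be the value of $F$ when the $(i,j)$ entry of $M^t$ is replaced by $a$. Then
$$\frac d{dt}\mathbb EF(M^t)=\sum_{i,j}\mathbb E\,\Delta_{ij},\qquad\Delta_{ij}=\mathbb E'\big[f_{ij}(x_{ij})-f_{ij}(y_{ij})\big],$$
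where $\mathbb E'$ conditions on the other entries.

We may assume $2\mu\le(8b)^{-p}$, since otherwise $\mathrm{Err}\ge1$. There are two cases.

If $f_{ij}$ vanishes on $\{|a|\le1/(8b)\}$, then $\Delta_{ij}\ge-\mathbb P(|y_{ij}|>1/(8b))$.

If not, then by (6) we may apply (8) around any entry value $a$ with $|a|^p\le2\mu$. The polynomial cancels by moment matching. Thus $|\Delta_{ij}|\le Cq^8\mu\,w_{ij}^p$, with $w_{ij}$ evaluated at entry value $a$. Since $|M^t_{ij}|^p\le2\mu$ with probability at least $1/2$, averaging over $a$ gives
$$|\Delta_{ij}|\le Cq^8\mu\,\mathbb E'\,w_{ij}(M^t)^p.$$

Now sum over $i,j$, use (7), and integrate over $t$. ∎

## 3. The Ginibre resolvent at a point

Let $G(z)=(z-Y)^{-1}$ with $\frac12\le|z|\le3$, and put
$$\alpha=\sqrt n(|z|^2-1),\qquad u=n^{1/4}/\|G(z)e_1\|_2 .$$

**Proposition 7.** The following hold for large $n$.

(a) If $\alpha\ge1$, then $\mathbb P(u\le\sqrt\alpha/4)\le C\exp(-c\min(\alpha,\log n)^2)$.

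(b) If $\alpha\ge-R$, then $\mathbb P(u\le\varepsilon)\le C_R\,\varepsilon^{1/6}$ for all $\varepsilon>0$.

(c) Fix $0<\kappa\le1/20$ and $0<\theta<1/2$. If $\alpha\ge1$, then
$$\mathbb P(u\le n^{-\kappa})\le Cn^{-\kappa/4}e^{-\theta\alpha^2/2}+n^{-10}.$$
If $|\operatorname{Im}z|\ge n^{-2/5}$, this holds for every fixed $\theta<1$.

(d) If $\mathbb F=\mathbb R$ and $\log n\le\alpha\le\sqrt n/20$, then $\mathbb Eu^2\le10\alpha$.

### 3.1 A recursion

We use the standard Hessenberg reduction, as in [TV]. An orthogonal or unitary conjugation fixing $e_1$ turns $Y$ into an upper Hessenberg matrix with independent entries. On and above the diagonal they are Gaussian with variance $1/n$. The subdiagonal entries, from the bottom up, are $b_1,\dots,b_{n-1}>0$, with $\beta nb_m^2\sim\chi^2_{\beta m}$.

Let $H_m$ be the bottom-right $m\times m$ block. Write $\mathbb P_m,\mathbb E_m$ for conditioning on $H_m$. Let $v_m$ be the unit vector with positive last coordinate such that $(z-H_m)v_m=U_me_1$ for some scalar $U_m$. Then $\|Ge_1\|_2=1/|U_n|$, and
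$$v_{m+1}=\frac{(U_m,\ b_mv_m)}{\sqrt{b_m^2+|U_m|^2}},\qquad U_{m+1}=\frac{zU_m}{\sqrt{b_m^2+|U_m|^2}}-e_1^TH_{m+1}v_{m+1}.\tag{9}$$

Put $\omega=z/|z|$ and
$$u_m=n^{1/4}\omega^{-m}U_m,\qquad\alpha_m=\alpha+\frac{n-m}{\sqrt n},\qquad\eta_m=\sqrt n\Big(b_m^2-\frac mn\Big).$$
Then $u=|u_n|$, and (9) becomes
$$u_{m+1}=u_m\Big(1-\frac{\alpha_m-|u_m|^2-\eta_m}{|z|^2\sqrt n}\Big)^{-1/2}+n^{-1/4}g_{m+1}.\tag{10}$$
The modulus of the first term is increasing in $|u_m|$. The variable $\eta_m$ is centered, uniformly subexponential and independent of $H_m$.

Given $H_m$ and $b_m$, the variable $g_{m+1}$ is centered Gaussian, with
$$\mathbb E|g_{m+1}|^2=1,\qquad\mathbb Eg_{m+1}^2=\omega^{-2(m+1)}\varpi_{m+1}.$$
Here $\varpi_m=v_m^Tv_m$ in the real case and $\varpi_m=0$ in the complex case. By (9),
$$|\varpi_{m+1}-\varpi_m|\le2|U_m|^2/b_m^2.\tag{11}$$

**Lemma 8.** Let $\tau=k/\sqrt n\in[n^{-1/5},\tau_0]$, where $\tau_0$ is a small constant, and let $\Lambda=\tau^{-1/20}$. Suppose $m+k\le n$ and $|\alpha|,|\alpha_m|\le\Lambda^2$. Put $Z=k^{-1/2}\sum_{l=1}^kg_{m+l}$, so that $\mathbb E_mZ=0$ and $\mathbb E_m|Z|^2=1$.

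Outside an event of $\mathbb P_m$-probability $Ce^{-c\Lambda}$, we have $|Z|\le\Lambda$ and the following.

(i) If $|u_m|\le\Lambda$, then $|u_{m+k}-u_m|\le C\tau^{0.45}$ and
$$u_{m+k}=u_m+\tfrac\tau2(\alpha_m-|u_m|^2)u_m+\sqrt\tau Z+O(\tau^{1.35}).$$

(ii) If $|u_m|>\Lambda$, then $|u_{m+k}|\ge\Lambda/2$.

Moreover:

(iii) If $|u_m|\le\Lambda$, then $|\mathbb E_mZ^2|\le C/(k|\operatorname{Im}z|)+C\tau^{0.9}$.

(iv) $\mathbb P_m(|u_{m+k}|\le\tau^{3/4})\le C\tau^{1/4}1_{\{|u_m|\le1\}}+Ce^{-c\Lambda}$.

**Proof.** Note that $\Lambda\le n^{1/100}$. By the maximal Bernstein inequality for martingales, outside an event of the stated probability we have, for all $1\le j\le k$,
$$\Big|\sum_{l=1}^jg_{m+l}\Big|\le\Lambda\sqrt k,\qquad|\eta_{m+j-1}|\le n^{1/100},\qquad\Big|\sum_{l=m}^{m+j-1}u_l1_{\{|u_l|\le2\Lambda\}}\eta_l\Big|\le\Lambda^2\sqrt k .$$
Call this the good event. On it, whenever $|u_l|\le2\Lambda$, (10) gives
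$$u_{l+1}-u_l=\frac{u_l(\alpha_l-|u_l|^2-\eta_l)}{2\sqrt n}+n^{-1/4}g_{l+1}+O(n^{-0.95}).$$
So over any stretch on which $|u_l|\le2\Lambda$, the displacement is $O(\Lambda\sqrt\tau)=O(\tau^{0.45})$.

If $|u_m|\le\Lambda$, the path therefore stays below $2\Lambda$. Freezing the drift at its initial value costs $O(\Lambda^3\tau^{3/2})=O(\tau^{1.35})$, and the other errors are smaller. This proves (i).

If $|u_m|>\Lambda$, monotonicity in (10) shows that $|u_l|\ge3\Lambda/4$ at the first time that $|u_l|\le\Lambda$. The displacement bound then gives (ii).

If $|u_m|\le\Lambda$, then (11) gives $|\varpi_{m+l}-\varpi_m|\le C\Lambda^2\tau=C\tau^{0.9}$ on the good event. We have $\mathbb E_mZ^2=k^{-1}\sum_l\omega^{-2(m+l)}\mathbb E_m\varpi_{m+l}$. Summing the geometric series proves (iii).

For (iv), parts (i) and (ii) let us assume $|u_m|\le1$. On the good event, $|u_{m+k}|\le\tau^{3/4}$ forces $Z$ into a disc of radius $2\tau^{1/4}$ determined by $H_m$.

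Identify $\mathbb C$ with $\mathbb R^2$ and write $\omega^lg_l=Q(\varpi_l)\gamma_l$. Here $Q$ is the positive square root of the conditional covariance, and the $\gamma_l$ are independent standard Gaussian vectors. Replacing each $\varpi_l$ by $\varpi_m$ turns $Z$ into a conditionally Gaussian variable $Z^0$ with $\mathbb E_m|Z^0|^2=1$.

The map $Q$ is $\frac12$-Hölder. So on the good event, $Z-Z^0$ agrees with a martingale sum of variance at most $C\tau^{0.9}$. By Chebyshev's inequality, that sum exceeds $\tau^{1/4}$ with probability at most $C\tau^{0.4}$. Finally, $Z^0$ has variance at least $1/2$ in some real direction. It therefore lies in a given disc of radius $3\tau^{1/4}$ with probability at most $C\tau^{1/4}$. ∎

### 3.2 Proof of Proposition 7

*Parts (a) and (c) for $1\le\alpha\le\log n$.* Take $k=\lceil n^{1/2-\kappa}\rceil$. In general let $J=2$. If $|\operatorname{Im}z|\ge n^{-2/5}$, let $J$ be any fixed number in $(1,2]$. By Lemma 8(iii), $1+|\mathbb E_mZ^2|\le J$ when $|u_m|\le\Lambda$.

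Fix $0<\theta<1/J$, and set
$$W_m=\exp\big(\tfrac\theta2(\alpha-|u_m|^2)_+^2\big).$$
We claim that, whenever $\alpha_m\le\log^2n$,
$$\mathbb E_mW_{m+k}\le(1-\theta\alpha\tau/2)W_m+C\alpha\tau.\tag{12}$$
Since $W_m\le e^{\log^2n}$, the exceptional event of Lemma 8 is negligible here.

Write $x=|u_m|^2$ and $y=(\alpha-x)_+$. If $x>\alpha+1$, then $W_{m+k}=1$ on the good event, and (12) follows. Otherwise, on the good event,
$$\Delta:=|u_{m+k}|^2-x=\tau(\alpha_m-x)x+2\sqrt\tau\operatorname{Re}(\bar u_mZ)+\tau|Z|^2+O(\tau^{1.3}).$$
We also have $W_{m+k}\le W_m\exp(-\theta y\Delta+\theta\Delta^2/2)$. Expand the exponential to second order. Use $y(\alpha_m-x)\ge y^2$ and $\mathbb E_m(2\operatorname{Re}\bar u_mZ)^2\le2Jx$. This gives
$$\mathbb E_mW_{m+k}\le W_m\Big(1+\theta\tau\big[Jx-y-(1-\theta J)xy^2\big]+O(\tau^{1.2})\Big).$$
If $(1-\theta J)y^2\ge J+1$, the bracket is at most $-x-y=-\alpha$. Otherwise $W_m\le C$ and the bracket is at most $4\alpha$. This proves (12).

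Iterate (12) over $\lceil2\alpha/\tau\rceil$ blocks, starting from the trivial bound $W\le e^{\theta\alpha^2/2}$. We obtain $\mathbb EW_n\le C$ and $\mathbb EW_{n-k}\le C$.

The first bound gives (a). The second gives $\mathbb P(|u_{n-k}|\le1)\le Ce^{-\theta(\alpha-1)^2/2}$. Together with Lemma 8(iv), this gives (c) after an arbitrarily small decrease of $\theta$.

*Parts (a) and (c) for $\alpha\ge\log n$.* Let $\varrho_m=\min(|u_m|,\sqrt\alpha/2)$. In (10), use monotonicity and $(1-x)^{-1/2}\ge1+x/2$, and project the noise on the direction of $u_m$. This gives
$$|u_{m+1}|\ge\varrho_m+\frac{\varrho_m(\alpha-\varrho_m^2)}{2|z|^2\sqrt n}+n^{-1/4}D_m,$$
where
$$D_m=\operatorname{Re}\frac{\bar u_mg_{m+1}}{|u_m|}-\frac{\varrho_m\eta_m}{2|z|^2n^{1/4}}$$
are uniformly subexponential martingale differences.

We have $|u_1|\ge\sqrt\alpha/2$ except with probability $e^{-cn}$. Suppose $j$ is the first time that $|u_j|\le\sqrt\alpha/4$. Let $i<j$ be the last earlier time that $|u_i|\ge\sqrt\alpha/2$. Then
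$$-\sum_{m=i}^{j-1}D_m\ge\tfrac14n^{1/4}\sqrt\alpha+c(j-i)\alpha^{3/2}n^{-1/4}\ge c\max\big(\alpha\sqrt{j-i},\,n^{1/4}\big).$$
Bernstein's inequality and a union bound over $i,j$ prove (a). In this range (a) implies (c).

*Part (b).* Let $n^{-3/20}\le\varepsilon\le\varepsilon_0(R)$, and take $k=\lceil\varepsilon^{4/3}\sqrt n\rceil$. If $|\alpha|+1\le\Lambda^2$, use Lemma 8(iv). Otherwise $\alpha\ge\Lambda^2-1$, and we use (a). In both cases $\mathbb P(u\le\varepsilon)\le C\varepsilon^{1/3}$.

For smaller $\varepsilon$, the last step of (10) gives the bound $Cn^{1/4}\varepsilon$. It remains to note that $\min(n^{-1/20},n^{1/4}\varepsilon)\le\varepsilon^{1/6}$.

*Part (d).* Let $a=|z|^2-1$ and $h_m=\mathbb E|U_m|^2\le2$. Apply Jensen's inequality to (9), using $\mathbb Eb_m^{-2}=n/(m-2)$. During the last $\lceil1/a\rceil$ steps this gives
$$h_{m+1}\le\Psi(h_m),\qquad\Psi(h)=\frac{(1+a)h}{1-a+h}+\frac1n.$$
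The function $\Psi$ is increasing, and $\Psi(h)\le h-h^2/4$ on $[10a,2]$. So $1/h_m$ grows by at least $1/4$ per step until $h_m\le10a$, and that bound then persists. Hence $h_n\le10a$. ∎

## 4. Universality

### 4.1 From one point to a contour

The law of $Y$ is invariant under conjugation by a Haar orthogonal or unitary matrix $O$. For a fixed matrix $A$, the Paley–Zygmund inequality gives $\|AOe_1\|_2\ge\|A\|_{\rm HS}/(2\sqrt n)$ with probability at least $c$. Comparing tails and integrating, we get, for all $\varepsilon>0$,
$$\mathbb E\log_+\frac{\varepsilon\|G(z)\|_{\rm HS}}{2n^{3/4}}\le C\,\mathbb E\log_+\frac\varepsilon u .\tag{13}$$
By Proposition 7(a) and (b), it follows that for $\alpha\ge-R$,
$$\mathbb E\log_+\big(\sqrt{\max(\alpha,1)}\;n^{-3/4}\|G(z)\|_{\rm HS}\big)\le C_R.\tag{14}$$
For $\varepsilon\le n$, part (b) also bounds the right side of (13) by
$$C\log n\;\mathbb P(u\le\varepsilon)+n^{-10}.\tag{15}$$

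**Lemma 9.** Suppose $K_{4r}\subset\{\frac12\le|z|\le3\}$ and $t\le n^{0.9}$. Put
$$I=\frac1{\pi r^2}\int_{K_{4r}}\mathbb E\log_+\big(\|G(z)\|_{\rm HS}/t\big)\,d^2z .$$
For fixed $A\ge e$ and $s\ge4$,
$$\mathbb P\Big(\mathcal R_p(Y)>A^5\mathcal N^{p/s}(n^{2-p}t^p+n)\Big)\le\mathbb P(\operatorname{spec}Y\cap K_{4r}\ne\emptyset)+\frac I{\log A}+\frac{C_s}A+o(1).$$

**Proof.** If $K_{4r}$ contains no eigenvalue, then $\log_+(\|G\|_{\rm HS}/t)$ is subharmonic there. By the sub-mean value property and Markov's inequality, $\|G\|_{\rm HS}\le At$ on $K_{3r}$ outside a further event of probability $I/\log A$.

Next we bound the trace. We have $zG_{aa}-1=e_a^TY\,Ge_a$, and the line spanned by $Ge_a$ is determined by the rows of $Y$ other than row $a$. Hence
$$|zG_{aa}-1|\le n^{-1/2}\log n\,\|Ge_a\|_2$$
for all $a$ and all $z$ in an $n^{-2}$-net of $K_{3r}$, with probability $1-o(1)$. Sum over $a$, and use the resolvent identity between net points. This gives $|\operatorname{tr}G|\le3n$ on $K_{3r}$.

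Let $\mathcal E$ be the event that $K_{4r}$ contains no eigenvalue and that $\|G\|_{\rm HS}\le At$ and $|\operatorname{tr}G|\le3n$ on $K_{3r}$. It is invariant under conjugation.

For a fixed matrix $M$, the moment bounds for linear and quadratic forms on the sphere give
$$\big\|(O^*MO)_{ab}-\delta_{ab}\operatorname{tr}M/n\big\|_{L^s}\le C_s\|M\|_{\rm HS}/n.\tag{16}$$
For $a\ne b$, one conditions on $Oe_a$. By (16) and the sub-mean value property,
$$\mathbb E\Big[\sup_{K_{2r}}|G_{ab}|^s;\mathcal E\Big]\le C_s\,\mathcal N\,(At/n+\delta_{ab})^s.$$
Thus $\mathbb E[\mathcal R_p;\mathcal E]\le C_sA^4\mathcal N^{p/s}(n^{2-p}t^p+n)$. Markov's inequality completes the proof. ∎

### 4.2 A criterion

**Proposition 10.** Fix $p\in(8/3,4]$. Let the law of $\xi$ depend on $n$, and suppose its moments of order less than $p$ are Gaussian.

(a) If $\mathbb E|\xi|^p=o(n^{3p/4-2})$, then edge universality holds.

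(b) If $\mathbb E|\xi|^p=O(n^{3p/4-2-\varepsilon})$ for some $\varepsilon>0$, then the Gumbel laws hold.

**Proof of (a).** Take a finite grid of squares with no side on the real axis. Let $K$ be the image of their boundaries under $\zeta\mapsto z_0(1+\zeta/\sqrt n)$. Let $r=\eta/\sqrt n$ with $\eta$ small and fixed.

By (G1), $K_{4r}$ contains an eigenvalue of $Y$ with probability $O(\eta)$. With $t=n^{3/4}$, both $\mathcal N$ and $I$ are bounded, by (14). Lemma 9 gives
$$\mathbb P\big(\mathcal R_p(Y)>C_\eta n^{2-p/4}\big)=O(\eta)+o(1).$$
For $B=C_\eta n^{2-p/4}$ we have $\mu B=O(n^{2-3p/4}\,\mathbb E|\xi|^p)\to0$.

Apply (2) and then let $\eta\to0$. The joint laws of the counts in the squares, for $X$ and for $Y$, are at total variation distance $o(1)$. The Gaussian counts have bounded means. Approximating $f$ by step functions proves (a).

**Proof of (b).** Fix a small $\kappa>0$, and put
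$$r=n^{-1/2-\kappa/10},\qquad\theta=1-\kappa/10,\qquad t=2n^{3/4+\kappa}.$$
For the spectral radius, let $K$ be the circle of radius $1+\sqrt{\gamma/4n}+x/\sqrt{4n\gamma}$. On $K_{4r}$ we have $\alpha\ge\sqrt\gamma-1$.

For the rightmost eigenvalue, let $K$ be the circle $|z|=2$ together with its chord $\operatorname{Re}z=1+\sqrt{\gamma'/4n}+x/\sqrt{4n\gamma'}$. Within distance $4r$ of the chord, $\alpha\ge\sqrt{\gamma'}-1+\sqrt n(\operatorname{Im}z)^2$.

In both cases,
$$\int_{K_{4r}}e^{-\theta\alpha^2/2}\,d^2z\le r\,n^{-\theta/2+o(1)}.$$
By (G1), the expected number of eigenvalues of $Y$ in $K_{4r}$ is at most
$$r\,n^{1-\theta/2+o(1)}+Cr\sqrt n+o(1)\to0.$$

Now use (13), (15) and Proposition 7(c). In the strip $|\operatorname{Im}z|<n^{-2/5}$, use the exponent $0.45$ in place of $\theta$, and note that $\alpha^2/2\ge(\frac14-o(1))\log n$. We get
$$I\le r^{-1}n^{-\kappa/5+o(1)}\big(n^{-\theta/2}+n^{-2/5-0.45/4}\big)+o(1)\to0.$$

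Since $\mathcal N\le n$, Lemma 9 with $s$ large shows that $\mathcal R_p(Y)\le B:=n^{2-p/4+5\kappa}$ with probability tending to one. Finally $\mu B=O(n^{5\kappa-\varepsilon})$. Take $\kappa<\varepsilon/5$ and apply (2) and (G3). ∎

**Proof of Theorems 2 and 4.** For Theorem 2, decrease $p$ so that $8/3<p\le3$, and apply Proposition 10(b).

For Theorem 4, take $p=4$. The normalized sparse entry has vanishing third moments and fourth moment $O(n/d)$. ∎

### 4.3 Sufficiency in Theorem 1

We truncate while keeping two moments exactly. Fix $\varepsilon\in(0,1)$ and a level $T$. Let $H$ be the union of $\{|\xi|>T\}$ and an independent event of probability $\varepsilon n^{-2}$.

On $H$, replace $\xi$ by an independent Gaussian variable with the same conditional mean and real covariance matrix. The resulting variable $\tilde\xi$ has the same first and second moments as $\xi$. For $2<p\le3$,
$$\mathbb E|\tilde\xi|^p\le\mathbb E\big[|\xi|^p;|\xi|\le T\big]+C(n^2/\varepsilon)^{p/2-1}\Big(\mathbb E\big[|\xi|^2;|\xi|>T\big]+n^{-2}\Big)^{p/2}.\tag{17}$$
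The two matrices differ with probability at most $\varepsilon+n^2\mathbb P(|\xi|>T)$.

Assume (1), and take $T=n^{3/4}$ and $p=3$. Then
$$n^2\mathbb P(|\xi|>T)\to0,\qquad\mathbb E[|\xi|^3;|\xi|\le T]=o(n^{1/4}),\qquad\mathbb E[|\xi|^2;|\xi|>T]=o(n^{-1/2}).$$
So $\mathbb E|\tilde\xi|^3=o(n^{1/4})$. Apply Proposition 10(a) and let $\varepsilon\to0$. ∎

## 5. Necessity in Theorem 1

Suppose that (1) fails and edge universality holds. We find an event of probability bounded below on which the edge retreats from the unit circle.

**Choice of scales.** Let $|\xi|_\infty=\max(|\operatorname{Re}\xi|,|\operatorname{Im}\xi|)$. Put $\bar F(t)=\mathbb P(|\xi|_\infty>t)$ and $\psi(t)=t^{8/3}\bar F(t)$. There is a sequence $T\to\infty$ along which
$$\psi(T)\ge c,\qquad\sup_{t\le T}\psi(t)\le C\psi(T).$$
If $\psi$ is bounded, this follows from $\limsup\psi>0$. If $\psi$ is unbounded, choose near-record values. Integrating the tail gives
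$$\mathbb E[|\xi|^3;|\xi|_\infty\le T]\le CT^3\bar F(T).$$

Fix a large $N$. The constants $c,C$ below do not depend on it. Let $n$ be the largest even integer with $n^2\bar F(T)\le N$. The event $E=\{\max_{ij}|\xi_{ij}|_\infty\le T\}$ has probability tending to $e^{-N}$.

Given $E$, the $\xi_{ij}$ are i.i.d. with some mean $m_0$ and variance $\sigma^2=1-v$. In the complex case their real and imaginary parts remain i.i.d. Cauchy–Schwarz gives $|m_0|=o(\bar F(T)^{1/2})=o(1/n)$. Also $v\to0$ and
$$v\ge\tfrac12T^2\bar F(T),\qquad\text{so}\qquad\sqrt n\,v\ge cN^{1/4}.$$

Given $E$, the entries of $X/\sigma$ have the same first two moments as those of
$$Y'=Y+\frac{m_0}{\sigma\sqrt n}\mathbf 1\mathbf 1^T.$$
Moreover $d_{\rm TV}(Y',Y)\le Cn|m_0|\to0$.

Let $z_0$ be uniform on the unit circle and independent of $X$. Let $D_k$ be the disc of radius $n^{-1/2}$ centered at $z_0(1+3\mathrm ik/\sqrt n)$.

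**Claim.** For every fixed $k$,
$$\limsup_n\mathbb P(\operatorname{spec}X\cap D_k\ne\emptyset\mid E)\le\varepsilon_N,$$
where $\varepsilon_N$ does not depend on $k$ and tends to zero as $N\to\infty$.

*Case 1: $\sqrt n\,v\ge\log^2n$.* We use the second moment of the characteristic polynomial [BCG] and Jensen's formula, as in [MR]. Orthogonality of the monomials gives, for $|w|=1$,
$$\mathbb E|\det(1-wY)|^2=\sum_{j=0}^n\frac{n!}{(n-j)!\,n^j}\le n+1.$$
After a rotation, the mean of $Y'$ is $o(1)E_{11}$. Expanding in that entry gives the bound $Cn$ for $Y'$.

By multilinearity, this second moment depends only on the means and variances of the entries. So the same bound holds for $X/\sigma$ given $E$. Jensen's formula and concavity of the logarithm yield
$$\mathbb E\Big[\sum_i\log_+\big(|\lambda_i(X)|/\sigma\big)\,\Big|\,E\Big]\le C\log n .$$
The expected number of eigenvalues of modulus at least $1-v/4$ is therefore at most $Cv^{-1}\log n=o(\sqrt n)$. Only these can lie in $D_k$, and each does so with probability $O(n^{-1/2})$ over $z_0$.

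*Case 2: $\sqrt n\,v<\log^2n$.* Fix a non-real $z_0$. Take $K=D_k/\sigma$, $r=n^{-1/2}$, $p=3$ and $t=\sqrt{n/v}$. For large $N$ we have $\alpha\ge\sqrt n\,v/2$ on $K_{4r}$. Both $\mathcal N$ and $I$ are bounded, by (14).

By (G1) and Lemma 9, the choice $B=CA^5n^{1/2}v^{-3/2}$ gives
$$\mathbb P(\mathcal R_3(Y')>B)\le Ce^{-cnv^2}+C/\log A+o(1).$$
We can take $\mu=Cn^{-3/2}T^3\bar F(T)$, and then
$$\mu B\le CA^5\,n^{-1}T^3\bar F(T)\,\big(T^2\bar F(T)\big)^{-3/2}\le CA^5N^{-1/2}.$$
Apply Theorem 6 with $\mathcal U=\Omega$ and $A=N^{1/20}$, and average over $z_0$. This proves the claim.

**The contradiction.** Let $S_Q$ be the fraction of the discs $D_1,\dots,D_Q$ that contain an eigenvalue of $X$.

For the limit process in (G2), each of the corresponding discs is occupied with the same probability $p_0>0$. For disjoint discs $D,D'$, Fischer's inequality for the kernel $\mathsf K$ gives
$$\det(1-\mathsf K_{D\cup D'})\le\det(1-\mathsf K_D)\det(1-\mathsf K_{D'}).$$
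So the occupation indicators are negatively correlated. Edge universality, Chebyshev's inequality and dominated convergence in $z_0$ now give
$$\limsup_n\mathbb P(S_Q\le p_0/2)\le\frac4{p_0^2Q}.$$

On the other hand, fix $N$ with $\varepsilon_N\le p_0/4$. The claim and Markov's inequality give $\liminf_n\mathbb P(S_Q\le p_0/2)\ge e^{-N}/2$ for every $Q$. This is a contradiction for large $Q$. ∎

## 6. Proof of Theorem 3

**Part (a).** We may take $\varepsilon$ small. Let $\delta=n^{4/p-2+\varepsilon}$, $K=\{|z|=1+\delta\}$, $r=\delta/8$ and $t=8\sqrt{n/\delta}$.

On $K_{4r}$ we have $\alpha\ge\sqrt n\,\delta\ge n^\varepsilon$. So $I\to0$ by (13), (15) and Proposition 7(a). By (G3), $\rho(Y)<1+\delta/2$ with probability tending to one.

For any $\varepsilon'>0$, Lemma 9 lets us take $B=n^{\varepsilon'}(n^{2-p/2}\delta^{-p/2}+n)$. Then
$$\mu B\le Cn^{\varepsilon'}\big(n^{-\varepsilon p/2}+n^{1-p/2}\big).$$
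Choose $\varepsilon'$ small and apply (2).

**Part (b).** Let $T=n^{2/\nu}$ and $\delta=T^2/n^2=n^{4/\nu-2}$. Fix a large $R$. With probability bounded below, exactly one $|\xi_{ij}|$ exceeds $T$, it is off-diagonal, and it lies in $[RT,CRT]$.

Condition on its position, say $(1,2)$, and on its value. The other entries are then i.i.d., with mean $o(1/n)$ and variance $\sigma^2=1-O(\delta)$. Put
$$s=\frac{\xi_{12}}{\sigma\sqrt n},\qquad z=\sqrt{1+s^2/n}.$$
Then $\sigma z>1+\delta$ for large $R$. It suffices to show that $\det(z-X/\sigma)<0$ with probability bounded below, since this forces a real eigenvalue of $X$ beyond $\sigma z$.

Choose $p\in(\nu,3)$ so close to $\nu$ that $|s|^p\le n$ for large $n$. We apply Theorem 6 with $L(\cdot)=\cdot-sE_{12}$, with $K=\{z\}$, and with $\mathcal U$ the set where $\det(L(z)-M)<0$. The $(1,2)$ entries of both matrices are set to zero. Letting $r\downarrow0$ replaces $\mathcal R_p$ by the $p$-th power of the entrywise $\ell^p$ norm $\|\cdot\|_p$ of the resolvent at $z$.

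As in Section 5, the mean of the Gaussian comparison matrix can be removed at total variation cost $o(1)$. We are left with $z-Y-s'E_{12}$, where $s'=s-Y_{12}$. Its determinant is
$$\det(z-Y)\,(1-s'G_{21}).$$
By (G3), $\det(z-Y)>0$ with probability tending to one.

Here $\alpha=s^2/\sqrt n$. By (14), $\|G\|_{\rm HS}=O(n/|s|)$ in probability. The trace bound and (16), as in Lemma 9, give
$$|G_{11}|=O(1),\qquad\|G\|_p^p=O(n^2|s|^{-p}),\qquad\|Ge_1\|_p^p+\|e_2^TG\|_p^p=O(n|s|^{-p})$$
in probability, with constants independent of $R$.

By Proposition 7(d), $\|Ge_1\|_2^2\ge n/(20s^2)$ with probability at least $1/2$, and $n/s^2\to\infty$. The vector $(G_{21},\dots,G_{n1})$ has a rotation-invariant law. Hence $\mathbb P(s'G_{21}\ge2)\ge c_1$ for an absolute constant $c_1>0$.

On this event, (5) bounds the $\ell^p$ norm of the perturbed resolvent by $\|G\|_p+|s'|\,\|Ge_1\|_p\|e_2^TG\|_p$. So with probability at least $c_1/2$, the determinant is negative and $\mathcal R_p<B:=Cn^2|s|^{-p}$.

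Finally, $\mu\le Cn^{-p/2}T^{p-\nu}$, so $\mu B\le CR^{-p}$. For large $R$, Theorem 6 gives a negative determinant with probability at least $c_1/4$. ∎

## 7. Proof of Theorem 5

Let $D=\operatorname{diag}(\Sigma,I)$, and let $\mathcal X$ be the matrix $\mathcal Y$ with $S=0$ and $\Sigma=I$. Then
$$z-\mathcal Y=D\,(L(z)-\mathcal X)\,D^*,\qquad L(z)=D^{-1}(z-\mathcal S)(D^*)^{-1}=z+VQ(z)V^*.$$
Here $V$ is a deterministic isometry of bounded rank. Take $r=\delta/6$. On $K_{3r}$, $Q$ is bounded and
$$\|(1+Q/z)^{-1}\|\le C\|L^{-1}\|\le Cn^{1/2-2\varepsilon}.$$

First let $\xi$ be a random sign, and put $G_0=(z-\mathcal X)^{-1}$. We quote [BCLL, Propositions A.1 and 3.2]. With probability tending to one, $\rho(\mathcal X)<\rho_*+\delta/2$, and on $K_{3r}$
$$\|G_0\|\le C,\qquad V^*G_0V=z^{-1}+O(n^{-1/2+\varepsilon}).$$
Uniformity in $z$ of the second bound follows from the first by a net argument.

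These bounds give
$$\det(z-\mathcal Y)=(1+o(1))\det(1-\mathcal X/z)\det(z-\mathcal S)\quad\text{on }K.$$
The argument principle proves the theorem for signs.

By Woodbury's identity, $(L-\mathcal X)^{-1}-G_0$ has bounded rank and norm $O(n^{1/2-2\varepsilon})$. Take $p=2+a/\log n$ with $a$ fixed. The sub-mean value property gives $\mathcal R_p\le B:=Cn$ for the sign matrix, with $C$ independent of $a$.

Now let $\xi$ be general, and apply (17) with $T=n$. Finite variance gives $n^2\mathbb P(|\xi|>n)\to0$. Since $n^{p-2}=e^a$, dominated convergence gives $\mathbb E|\tilde\xi|^p\le1+o(1)$. Therefore
$$\mu B\le Cn^{1-p/2}=Ce^{-a/2}.$$
For large $a$, the sum in Err vanishes for sign entries. The number of eigenvalues of $\mathcal Y$ inside $K$ is locally constant on $\Omega$, so Theorem 6 applies. Its constants do not depend on $p$. Let $n\to\infty$, then let $a\to\infty$ and send the coupling probability in (17) to zero. ∎
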